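\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Assumption}{Assumption}
\newcommand{\re}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Gaussian fluctuation bounds for tethered membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polymerized membrane is commonly modelled as a network of particles in $\re^p$ whose neighbours are joined by strings of bounded length. \citet{KKN1986} predicted that, without self-avoidance, such a network fluctuates like a network of Gaussian springs, so that a sheet of side $N$ has a radius of gyration of order $\sqrt{\log N}$. A string exerts no force until it is taut, which prevents a direct use of the classical variance inequalities. In this paper, the predicted order is established for every $p \geq 2$ and every isotropic attractive tether of finite length, convex or not. It is shown that the covariance of the membrane lies between two constant multiples of the Gaussian covariance, in the sense of quadratic forms. The result holds with free boundary on every graph of bounded degree whose cycles are generated by short cycles. This includes square and triangular sheets, triangulated shells and boxes of $\mathbb{Z}^d$. The main observation is that integrating out $p-1$ coordinates creates springs for the remaining one, and that these springs have a total stiffness bounded from below across every cut of the network.
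\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Context}

Consider a finite connected simple graph $G=(V,E)$ with $n \geq 2$ vertices, and place a particle at $\phi_z \in \re^p$ for each $z \in V$. Each edge $e$ is given an arbitrary orientation, and $\nabla\phi_e$ denotes the difference between the positions of its endpoints. With the centre of mass at the origin, the configurations form the space $\cX_p := \{\phi \in (\re^p)^V : \sum_z \phi_z = 0\}$. A \emph{phantom tethered membrane} is a random element of $\cX_p$ with density proportional to
\begin{equation}\label{eq:model}
 \prod_{e \in E} f(|\nabla\phi_e|),
\end{equation}
where $|\cdot|$ is the Euclidean norm and $f$ describes the tether. The word phantom indicates that the membrane may cross itself. The basic example is the \emph{hard tether} $f = \ind_{[0,1]}$, for which $\phi$ is uniform among the configurations in which no edge is longer than 1.

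The size of the membrane is measured by its radius of gyration $R_{\mathrm g}$, defined by $R_{\mathrm g}^2 := n^{-1}\sum_z \E|\phi_z|^2$. When $G$ is a path, the edge vectors are independent and $R_{\mathrm g}^2$ is of order $n$ for every tether. When $G$ is a sheet, they must sum to zero around each face, and only the Gaussian weight leads to a direct computation. The objective of this work is to show that the Gaussian computation gives the right order for tethers as well.

\subsection{Connecting tethered and Gaussian membranes}\label{sec:connecting}

On the basis of an approximate renormalization and of simulations, \citet{KKN1986,KKN1987} argued that entropy turns tethers into Gaussian springs at large scales. It would follow that $R_{\mathrm g}^2$ is of order $\log N$ for a sheet of side $N$. This is the usual description of a crumpled phantom membrane \citep{Bowick2001}. We are not aware of a proof for hard tethers in any dimension $p \geq 2$.

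The mathematical literature mostly concerns real-valued heights, that is $p=1$, where the hard tether is known as the hammock potential. \citet{BLL1975} bounded the fluctuations from above when $-\log f$ is uniformly convex, and pointed to the hammock as a case beyond their methods. \citet{Magazinov2022} obtained upper bounds on the torus for convex potentials whose second derivative is positive almost everywhere. \citet{Sellke2024} proved localization for a class of monotone potentials by extracting a Gaussian factor from each edge weight. This requires a quantitative lower bound on the derivative of the potential. Neither condition holds for a weight that is constant near the origin. \citet{Peled2017} treated real-valued Lipschitz functions on lattices of very high dimension. In the other direction, \citet{Milos2015} proved a logarithmic lower bound for the hammock on the two-dimensional torus. When $p \geq 2$, the positions are not ordered, and the monotonicity arguments available for real heights are lost.

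The contribution of this paper is a two-sided comparison with the Gaussian membrane for all $p \geq 2$ and all linear observables (Theorem~\ref{thm:main}). The upper bound makes essential use of the additional coordinates. Once the first coordinate of every particle is fixed, the other coordinates form a tethered membrane with shortened tethers. Stretching an edge in the first coordinate reduces the volume available to that membrane, and this loss of volume acts as a spring.

Several ingredients come from earlier work. Combining the Brascamp--Lieb inequality with a percolation estimate follows \citet{Magazinov2022}. Estimates on the rarity of taut edges were obtained for $p=1$ by \citet{Milos2015} and \citet{Cohen2020}; we give a different proof, which applies to all $p$. The parity argument used for cuts is that of \citet{Timar2013}. The lower bound uses an infinitesimal form of the deformations of \citet{Richthammer2007} and \citet{Milos2015}.

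\subsection{First example}\label{sec:example1}

Let $G$ be the box $\{1,\ldots,N\}^d$ with nearest-neighbour edges, where $N \geq 2$. We write $\asymp$ for equality up to constant factors that do not depend on $N$. The eigenvalues of the graph Laplacian are
\[
 4\sum_{i=1}^d \sin^2\Big(\frac{\pi j_i}{2N}\Big) \asymp \frac{|j|^2}{N^2}, \qquad j \in \{0,\ldots,N-1\}^d.
\]
Theorem~\ref{thm:main} therefore gives, for hard tethers in any dimension $p \geq 2$,
\[
 R_{\mathrm g}^2 \asymp N^{2-d}\sum_{j \neq 0}|j|^{-2} \asymp
 \begin{cases}
  \log N & \text{if } d=2,\\
  1 & \text{if } d \geq 3.
 \end{cases}
\]
The case $d=2$, $p=3$ is the predicted law for a sheet in physical space. When $d \geq 3$, the radius of gyration remains bounded, although the network can be stretched to a diameter of order $N$.

\section{Gaussian springs and convexity approaches}\label{sec:overview}

\subsection{Gaussian springs}

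Let $\bL$ be the Laplacian of $G$, with eigenvalues $0=\lambda_1<\lambda_2\leq\cdots\leq\lambda_n$. For $a \in \cX_1$, let $\psi \in \cX_1$ solve $\bL\psi=a$, and set
\begin{equation}\label{eq:green}
 \cG(a) := \sum_z a_z\psi_z = \sum_e (\nabla\psi_e)^2 .
\end{equation}
Summation by parts gives $\sum_z a_z u_z = \sum_e \nabla\psi_e\nabla u_e$ for all $u \in \re^V$. For the Gaussian weight $f(s)=\exp(-s^2/2)$, we have $\E|\sum_z a_z\phi_z|^2 = p\,\cG(a)$. When $a = \ind_{\{z\}}-\ind_{\{w\}}$, the quantity $\cG(a)$ is the effective resistance $R_{\mathrm{eff}}(z,w)$.

\subsection{Convexity approaches}\label{sec:convexity}

We use two classical results. The first is the theorem of \citet{Prekopa1973}: integrating a log-concave function over some of its variables yields a log-concave function of the others.

The second is Theorem 4.1 of \citet{BL1976}, which we need only for a linear function $X$. For a positive definite quadratic form $\cQ$, write
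\begin{equation}\label{eq:dual}
 \cQ^* := \sup_{u \neq 0}\frac{X(u)^2}{\cQ(u)} = \sup_u\,\{2X(u)-\cQ(u)\}.
\end{equation}
Let $\Omega$ be a bounded open convex set, and let $W$ be smooth with positive definite Hessian $\nabla^2W$ on a neighbourhood of its closure. Under the density proportional to $\exp(-W)$ on $\Omega$,
\begin{equation}\label{eq:BL}
 \Var(X) \leq \E\big[(\nabla^2 W)^*\big].
\end{equation}
For hard tethers, the energy is constant on the set of admissible configurations. Its Hessian is thus zero, and \eqref{eq:BL} gives no information. We shall apply it to a marginal distribution instead.

\section{Tethered membranes: Case of two or more coordinates}\label{sec:main}

In this section, we first represent the model through random tether lengths and show that taut edges are rare (Section~\ref{sec:lengths}). We next study the springs created by the transverse coordinates (Section~\ref{sec:stiffness}), and then state the comparison with the Gaussian membrane (Section~\ref{sec:fluctuations}). All proofs are in Appendix~\ref{sec:proofs}.

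\subsection{Random-length framework}\label{sec:lengths}

We ask that the tether be attractive and of finite length. No convexity or smoothness is required.

\begin{Assumption}\label{ass:tether}
The dimension $p$ is at least 2. The function $f:(0,\infty)\to[0,1]$ is non-increasing, vanishes on $(1,\infty)$ and satisfies $f(0+)=1$.
\end{Assumption}

The two occurrences of the value 1 are normalizations. The assumption covers hard tethers, the finitely extensible springs $f(s)=(1-s^2)_+^b$ with $b>0$, and step functions.

After a modification at countably many points, $f(s)=\nu([s,1])$ for a probability measure $\nu$ on $(0,1]$. The model \eqref{eq:model} is then the $\phi$-marginal of the distribution proportional to
\begin{equation}\label{eq:joint}
 \prod_{e}\ind\{|\nabla\phi_e|\leq\rho_e\}\,\dd\phi\,\prod_e\nu(\dd\rho_e).
\end{equation}
From now on, $\Prob$ refers to this joint distribution. Given the lengths $\rho$, the configuration $\phi$ is uniform on a symmetric convex body $K_\rho \subset \cX_p$.

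The second assumption says that the network has no large holes.

\begin{Assumption}\label{ass:graph}
The degrees in $G$ are at most $\Delta$. The edge set of every cycle is a symmetric difference of edge sets of cycles of length at most $k$.
\end{Assumption}

A box of $\mathbb{Z}^d$ satisfies it with $\Delta=2d$ and $k=4$. A connected planar graph of bounded degree satisfies it when its inner faces have bounded size.

We define the \emph{slack} of an edge by $s_e := \rho_e-|\nabla\phi_e|$.

\begin{Proposition}\label{prop:taut}
Under Assumptions~\ref{ass:tether} and~\ref{ass:graph}, there is a constant $C_1$, depending only on $f$, $p$ and $\Delta$, such that for all $\delta>0$ and $S\subset E$,
\[
 \Prob(s_e\leq\delta\text{ for all }e\in S)\leq\eta(\delta)^{|S|},\qquad\text{where } \eta(\delta):=\min\{1,C_1\delta\}^{1/\Delta^2}.
\]
\end{Proposition}

The proof integrates out some particles and replaces their weights by flat ones. It does not use reflection positivity, which is why a free boundary can be allowed.

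\subsection{Characterization of the induced stiffness}\label{sec:stiffness}

Write $\phi=(x,y)$, where $x\in\cX_1$ contains the first coordinates and $y\in\cX_q$ the other $q:=p-1\geq1$. For $h\in(0,\infty)^E$, let
\[
 M(h):=\{y\in\cX_q:|\nabla y_e|\leq h_e\text{ for all }e\},\qquad Z(h):=\vol M(h).
\]
Given $\rho$, the vector $x$ lies almost surely in $\Omega_\rho:=\{x:|\nabla x_e|<\rho_e\text{ for all }e\}$, and its density is proportional to $\exp(-W)$, where
\[
 W(x):=-\log Z(h(x)),\qquad h_e(x):=\sqrt{\rho_e^2-(\nabla x_e)^2}\in(0,1].
\]
The function $\log Z$ is non-decreasing in each variable, and it is concave by Pr\'ekopa's theorem. Let $\sigma=(\sigma_e)_{e \in E}$ be its supergradient of smallest norm at $h=h(x)$. This is a Borel function of $(\rho,x)$ with non-negative components, and
\begin{equation}\label{eq:super}
 \log Z(h')\leq\log Z(h)+\sum_e\sigma_e(h'_e-h_e),\qquad h'\in(0,\infty)^E.
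\end{equation}
We call $\sigma_e$ the \emph{induced stiffness} of $e$. It can be zero, for instance when $h_e$ exceeds the sum of $h$ along another path between the endpoints of $e$.

Some notation is needed to describe where the stiffness is located. Let $d(e,g)$ be the distance between two edges in the line graph of $G$, and let $B(e,r)$ be the closed ball of radius $r$ for this distance. It has at most $(2\Delta)^r$ elements. For $A\subset V$, the \emph{cut} $\partial A$ is the set of edges with exactly one endpoint in $A$. Given an integer $m\geq1$, an edge $e$ is \emph{bad} if some self-avoiding path of $m$ edges starts at an endpoint of $e$ and satisfies $\sum_g h_g<6$, the sum being over the edges of the path. Otherwise, $e$ is \emph{good}. Finally, let
\[
 \cQ_x(u):=\sum_e\sigma_e(\nabla u_e)^2,\qquad c_m:=\tfrac13\log\big(1+2^{-q(2\Delta)^m}\big).
\]

\begin{Lemma}\label{lem:stiffness}
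Under Assumptions~\ref{ass:tether} and~\ref{ass:graph}, the following hold for every $\rho$ and $x\in\Omega_\rho$.
\begin{description}
 \item[(a)] There is a linear form $\Lambda_x$ such that $W(x+u)\geq W(x)+\Lambda_x(u)+\frac12\cQ_x(u)$ whenever $x+u\in\Omega_\rho$.
 \item[(b)] Every non-empty cut satisfies $\sum_{g\in\partial A}\sigma_g\geq c_m$.
 \item[(c)] If $e\in\partial A$ is good, then $\sum_{g\in\partial A\cap B(e,m)}\sigma_g\geq c_m$.
\end{description}
\end{Lemma}

Part (a) identifies $\sigma$ as a set of spring constants. Part (b) says that these springs always hold the network together, and Part (c) says that they do so locally near a good edge. Since bad edges are rare, every edge can be replaced by a short chain of springs.

\begin{Proposition}\label{prop:paths}
Under Assumptions~\ref{ass:tether} and~\ref{ass:graph}, there are an integer $m$, depending only on $f$, $p$, $\Delta$ and $k$, and Borel functions $r_e=r_e(\rho,x)\leq3m(|E|+1)$ such that, for every $e \in E$,
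\begin{description}
 \item[(a)] $\E[(2\Delta)^{5r_e}]\leq(2\Delta)^{16m}$;
 \item[(b)] for every $\rho$ and $x\in\Omega_\rho$, the endpoints of $e$ are joined by a self-avoiding path whose edges $g$ lie in $B(e,r_e)$ and satisfy $\sigma_g\geq c_m(2\Delta)^{-r_e}$.
\end{description}
\end{Proposition}

\subsection{Fluctuation theory}\label{sec:fluctuations}

The main result of the paper can now be stated.

\begin{Theorem}\label{thm:main}
Under Assumptions~\ref{ass:tether} and~\ref{ass:graph}, there are constants $0<c\leq C<\infty$, depending only on $f$, $p$, $\Delta$ and $k$, such that
\begin{description}
 \item[(a)] the covariance is comparable to the Gaussian one:
 \[
  c\,\cG(a)\leq\E\Big|\sum_z a_z\phi_z\Big|^2\leq C\,\cG(a)\qquad\text{for all }a\in\cX_1;
 \]
 \item[(b)] $c\,R_{\mathrm{eff}}(z,w)\leq\E|\phi_z-\phi_w|^2\leq C\,R_{\mathrm{eff}}(z,w)$ for all $z,w\in V$;
 \item[(c)] the radius of gyration satisfies
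 \[
  \frac cn\sum_{j=2}^n\frac1{\lambda_j}\leq R_{\mathrm g}^2\leq\frac Cn\sum_{j=2}^n\frac1{\lambda_j}.
 \]
\end{description}
\end{Theorem}

Part (a) holds at all scales. In particular, the mean square amplitude of the $j$-th Laplacian mode is of order $1/\lambda_j$, as equipartition would give for springs. The constants do not depend on the size or shape of the network, and no attempt has been made to optimize them. The conditions on $p$ and on the cycles are used only for the upper bound.

\section{Second example: Triangulated sheets and shells}\label{sec:example2}

Simulations usually use a triangular mesh. A triangulated parallelogram of side $N$ is obtained from $\{1,\ldots,N\}^2$ by adding the increasing diagonal of each unit square. Assumption~\ref{ass:graph} holds with $\Delta=6$ and $k=3$.

The squared increment of a function along a diagonal is at most twice the sum of its squared increments along the bottom and right sides of that square. Hence the Laplacian of the triangulated sheet lies between one and three times that of the square sheet, in the sense of quadratic forms. The same is then true of the ordered eigenvalues, and the computation of Section~\ref{sec:example1} gives $R_{\mathrm g}^2\asymp\log N$.

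The theorem also applies to any triangulation of the sphere with bounded degrees, because its faces generate its cycles. Closed shells are thus covered, including those with irregular connectivity.

\section{Conclusion}

In this paper, we proved that phantom membranes with attractive tethers of finite length have the fluctuations of Gaussian membranes, up to constant factors, in every embedding dimension $p\geq2$. This establishes the $\sqrt{\log N}$ law for such sheets, with square or triangular mesh and free boundary.

The result has limits. The simulations of \citet{KKN1986} also imposed a minimal distance between neighbouring particles. The corresponding weight is not monotone and is not covered here, nor is self-avoidance. Our upper bound needs a transverse coordinate and says nothing about $p=1$. Finally, we determined the order of the covariance and not a scaling limit. Convergence to a vector-valued Gaussian free field is a natural question for future work.

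\appendix

\section{Proofs of the results in Section~\ref{sec:main} and an auxiliary result}\label{sec:proofs}

The proofs follow the order of the statements. Lemma~\ref{lem:scaling}, given at the end, is used for Proposition~\ref{prop:taut} and Lemma~\ref{lem:stiffness}. We write $\kappa_p$ for the volume of the unit ball of $\re^p$. Adding a common vector to all positions changes no gradient, so a function on $V$ is identified with its centred version when needed.

\begin{proof}[Proof of Proposition~\ref{prop:taut}]
We may suppose that $S\neq\emptyset$ and $C_1\delta<1$. At least $2|S|/\Delta$ vertices are incident to $S$. A greedy choice among them gives a set $I$ of pairwise non-adjacent vertices with
\[
 |I|\geq\frac{2|S|}{\Delta(\Delta+1)}\geq\frac{|S|}{\Delta^2}.
\]
For each $v\in I$, choose an edge $e(v)\in S$ incident to $v$. Instead of fixing the centre of mass, pin a vertex outside $I$ at the origin. This does not change the distribution of the gradients.

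For $v\in I$, let $D_v$ be the diameter of the set $\{\phi_w:w\text{ adjacent to }v\}$. It is a seminorm of these positions. We integrate the factors of \eqref{eq:joint} belonging to the edges at $v$ over $\phi_v$ and over the lengths of these edges. This can be done separately for each $v \in I$, because the vertices of $I$ are not adjacent.

Choose $t_0\in(0,1]$ with $f(t_0)\geq1/2$. If $D_v\leq t_0/2$, every point within $t_0/2$ of one neighbour of $v$ is within $t_0$ of all of them. The integral is therefore at least
\[
 2^{-\Delta}\kappa_p(t_0/2)^p\,\ind\{D_v\leq t_0/2\}.
\]
Under the restriction $s_{e(v)}\leq\delta$, the point $\phi_v$ lies in a shell of width $\delta$ and outer radius at most 1. The restricted integral is thus at most
\[
 p\kappa_p\delta\,\ind\{D_v\leq2\}.
\]

Now fix the lengths of the edges not incident to $I$. Let $J(t)$ be the volume of the set of positions on $V\setminus I$ that respect these lengths and satisfy $D_v\leq t$ for all $v\in I$. This set is symmetric and convex, and it is bounded because $G$ is connected. Apply Lemma~\ref{lem:scaling} once for each $v\in I$, with $\pi$ the map giving the positions of the neighbours of $v$ and with ratio $t_0/4$. We obtain
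\[
 J(t_0/2)\geq(t_0/4)^{p\Delta|I|}J(2).
\]
Integrating over the remaining lengths and dividing by the normalizing constant gives
\[
 \Prob(s_e\leq\delta\text{ for all }e\in S)\leq(C_1\delta)^{|I|},\qquad C_1:=p\,2^{\Delta}(2/t_0)^p(4/t_0)^{p\Delta}.
\]
The result follows from the bound on $|I|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stiffness}]
We begin with (a). On $(-\rho_e,\rho_e)$, the function $t\mapsto(\rho_e^2-t^2)^{1/2}$ has second derivative at most $-1/\rho_e\leq-1$. Hence
\[
 h_e(x+u)-h_e(x)\leq-\frac{\nabla x_e}{h_e(x)}\,\nabla u_e-\frac12(\nabla u_e)^2.
\]
Inserting this in \eqref{eq:super} and using $\sigma_e\geq0$ proves (a).

Parts (b) and (c) follow from one observation. Let $v:V\to\re^q$ and $e\in E$ satisfy $|\nabla v_e|=1$. Suppose that a set $F\subset E$ and a measurable set $M_0\subset M(h)$ satisfy
\begin{equation}\label{eq:inclusion}
 M_0+3v\subset M(h+3\,\ind_F).
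\end{equation}
For $y\in M_0$, we have $|\nabla y_e+3\nabla v_e|\geq2>h_e$. Thus $M_0+3v$ is disjoint from $M(h)$, and
\[
 Z(h+3\,\ind_F)\geq Z(h)+\vol M_0.
\]
By \eqref{eq:super},
\begin{equation}\label{eq:capacity}
 \sum_{g\in F}\sigma_g\geq\frac13\log\Big(1+\frac{\vol M_0}{Z(h)}\Big).
\end{equation}

Fix a unit vector $\omega\in\re^q$. For (b), take $v=\ind_A\,\omega$, $F=\partial A$ and $M_0=M(h)$, with $e$ any edge of the cut. Then \eqref{eq:inclusion} holds, and \eqref{eq:capacity} gives the lower bound $(\log2)/3\geq c_m$.

For (c), give each edge $g$ the length $h_g$, and let $t(z)$ be the resulting distance from $z$ to the nearer endpoint of $e$. Put $\tau(z):=(1-t(z)/6)_+$. Then $\tau=1$ at both endpoints of $e$, and $|\nabla\tau_g|\leq h_g/6$ for every $g$. Let $H$ be the set of edges with an endpoint at which $\tau>0$. Since $e$ is good, a shortest path to such an endpoint has at most $m-1$ edges. Therefore, $H\subset B(e,m)$. Take
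\[
 v=\ind_A\,\tau\,\omega,\qquad F=\partial A\cap H,\qquad M_0=\{y\in M(h):|\nabla y_g|\leq h_g/2\text{ for all }g\in H\}.
\]
We have $|\nabla v_e|=1$. Moreover, $|\nabla v_g|\leq1$ on $F$, $3|\nabla v_g|\leq h_g/2$ on $H\setminus F$, and $\nabla v_g=0$ outside $H$. This proves \eqref{eq:inclusion}. Lemma~\ref{lem:scaling}, applied with $\pi(y)=(\nabla y_g)_{g\in H}$, gives $\vol M_0\geq2^{-q|H|}Z(h)$. Since $|H|\leq(2\Delta)^m$, Part (c) follows from \eqref{eq:capacity}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Choose $m\geq k$ so large that $\eta(12/m)\leq(2\Delta)^{-42}$. A \emph{bad chain of length $\ell$ from $e$} is a sequence of bad edges $e_0=e,e_1,\ldots,e_{\ell-1}$ such that consecutive terms are at distance at most $3m$, and any two terms are at distance greater than $2m$. Let $\ell_e$ be the smallest $\ell\geq1$ for which no such chain exists, and set $r_e:=3m\ell_e$. Note that $\ell_e\leq|E|+1$.

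We first prove (a). For every edge $g$,
\[
 s_g\leq\rho_g-|\nabla x_g|\leq h_g.
\]
On the path that makes an edge bad, at least $m/2$ edges have $h_g\leq12/m$, and hence $s_g\leq12/m$. Call the set of these edges a witness. A given edge has at most $2\Delta^m2^m\leq(2\Delta)^{2m}$ possible witnesses, and they all lie within distance $m$ of it. The witnesses of different terms of a bad chain are thus disjoint. There are at most $(2\Delta)^{3m\ell}$ possible chains of length $\ell$ from $e$. By Proposition~\ref{prop:taut} and a union bound,
\[
 \Prob(\ell_e>\ell)\leq(2\Delta)^{5m\ell}\,\eta(12/m)^{m\ell/2}\leq(2\Delta)^{-16m\ell},\qquad\ell\geq0.
\]
Consequently,
\[
 \E[(2\Delta)^{5r_e}]\leq\sum_{\ell\geq1}(2\Delta)^{15m\ell-16m(\ell-1)}\leq(2\Delta)^{16m}.
\]

For (b), we first show that
\begin{equation}\label{eq:localcut}
 \sum_{g\in\partial A\cap B(e,r_e)}\sigma_g\geq c_m\qquad\text{whenever }e\in\partial A.
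\end{equation}
Say that two edges are linked if they lie on a common cycle of length at most $k$. Linked edges are at distance at most $m$. Let $\Gamma$ be the set of edges that can be reached from $e$ by a sequence of successively linked edges of $\partial A$.

A cycle of length at most $k$ either misses $\Gamma$, or meets $\Gamma$ and $\partial A$ in the same edges. In both cases, it contains an even number of edges of $\Gamma$. By Assumption~\ref{ass:graph}, so does every cycle. This implies that $\Gamma$ is itself a cut: it is the boundary of the set of vertices reached from a fixed vertex by crossing $\Gamma$ an odd number of times. If $\Gamma\subset B(e,r_e)$, then \eqref{eq:localcut} follows from Lemma~\ref{lem:stiffness}(b).

Otherwise, take a sequence of successively linked edges of $\Gamma$ that starts at $e$ and ends outside $B(e,r_e)$. Set $e_0=e$. Given $e_j$, let $e_{j+1}$ be the term following the last term of the sequence that is within distance $2m$ of $e_j$. Then $d(e_j,e_{j+1})\leq3m$, and all terms from $e_{j+1}$ onwards are at distance greater than $2m$ from $e_j$. Since $d(e,e_j)\leq3mj$ and the sequence ends at distance greater than $3m\ell_e$ from $e$, the edges $e_0,\ldots,e_{\ell_e-1}$ are all defined. They do not form a bad chain, so one of them, say $e_j$, is good. It belongs to $\partial A$, and $B(e_j,m)\subset B(e,r_e)$. Now \eqref{eq:localcut} follows from Lemma~\ref{lem:stiffness}(c).

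To conclude, let $A$ be the set of vertices that can be reached from one endpoint of $e$ through edges $g\in B(e,r_e)$ with $\sigma_g\geq c_m(2\Delta)^{-r_e}$. Suppose that the other endpoint is not in $A$. Then $e\in\partial A$, and the sum in \eqref{eq:localcut} has at most $(2\Delta)^{r_e}$ terms, each strictly smaller than $c_m(2\Delta)^{-r_e}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (b) is the case $a=\ind_{\{z\}}-\ind_{\{w\}}$ of Part (a). Part (c) follows by summing Part (a) over an orthonormal eigenbasis of $\bL$ in $\cX_1$.

For Part (a), fix $a\neq0$, let $\psi$ be as in \eqref{eq:green}, and put $X:=\sum_za_zx_z$. By rotation invariance, $\E|\sum_za_z\phi_z|^2=p\,\E[X^2]$. By symmetry, $\E[X\mid\rho]=0$.

\medskip\noindent\emph{Upper bound.}
Proposition~\ref{prop:paths}(b) gives, for every $u\in\cX_1$ and every edge $e$,
\[
 |\nabla u_e|\leq c_m^{-1/2}(2\Delta)^{r_e/2}\sum_{g\in B(e,r_e)}\sigma_g^{1/2}|\nabla u_g|.
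\]
In particular, $\cQ_x$ is positive definite on $\cX_1$. We multiply by $|\nabla\psi_e|$, sum over $e$ and apply the Cauchy--Schwarz inequality. Since $X(u)=\sum_e\nabla\psi_e\nabla u_e$, this gives, in the notation \eqref{eq:dual},
\begin{equation}\label{eq:Qstar}
 \cQ_x^*\leq\frac1{c_m}\sum_gT_g^2,\qquad T_g:=\sum_e|\nabla\psi_e|\,(2\Delta)^{r_e/2}\,\ind\{r_e\geq d(e,g)\}.
\end{equation}
Because the $r_e$ are bounded, $\cQ_x^*$ is a bounded function of $(\rho,x)$.

We next show that
\begin{equation}\label{eq:BLcond}
 \Var(X\mid\rho)\leq\E[\cQ_x^*\mid\rho].
\end{equation}
By Lemma~\ref{lem:stiffness}(a), $W$ is convex on $\Omega_\rho$. Its distributional Hessian is therefore a positive semi-definite matrix-valued measure. The density of the absolutely continuous part gives the second-order expansion of $W$ at almost every point \citep[Sections 6.3 and 6.4]{EG1992}. By Lemma~\ref{lem:stiffness}(a) again, this density is at least $\cQ_x$.

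Fix $0<\alpha<1$, and let $\zeta$ be a smooth probability density with sufficiently small support. On a neighbourhood of the closure of $\alpha\Omega_\rho$, we have $\nabla^2(W*\zeta)\geq\cQ*\zeta$. The second expression in \eqref{eq:dual} shows that $\cQ\mapsto\cQ^*$ is convex and decreasing. Hence
\[
 \big(\nabla^2(W*\zeta)\big)^*\leq\cQ^**\zeta.
\]
Apply \eqref{eq:BL} to $W*\zeta$ on $\alpha\Omega_\rho$. As the support of $\zeta$ shrinks to the origin, $W*\zeta\to W$ uniformly and $\cQ^**\zeta\to\cQ^*$ in $L^1$ on this set. Letting then $\alpha\to1$ proves \eqref{eq:BLcond}.

By Proposition~\ref{prop:paths}(a), for every $j\geq0$,
\[
 \E\big[(2\Delta)^{r_e}\ind\{r_e\geq j\}\big]\leq(2\Delta)^{16m-4j}.
\]
Minkowski's inequality therefore yields
\[
 \E[T_g^2]^{1/2}\leq(2\Delta)^{8m}\sum_e|\nabla\psi_e|\,(2\Delta)^{-2d(e,g)}.
\]
The symmetric matrix with entries $(2\Delta)^{-2d(e,g)}$ has row sums at most $\sum_{j\geq0}(2\Delta)^{-j}\leq2$, so its operator norm is at most 2. Together with \eqref{eq:Qstar} and \eqref{eq:BLcond}, this gives
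\[
 \E[X^2]\leq\frac{4(2\Delta)^{16m}}{c_m}\,\cG(a).
\]

\medskip\noindent\emph{Lower bound.}
Choose $\delta>0$, depending only on $f$, $p$ and $\Delta$, such that
\[
 \sum_{j\geq1}2j^2\Delta^{j-1}\eta(\delta)^j\leq\frac1{8\Delta}.
\]
Let $\mathcal C(z)$ be the component of $z$ in the graph formed by the edges with $s_e\leq\delta$, and put
\[
 O_z:=\max_{w\in\mathcal C(z)}|\psi_w-\psi_z|.
\]
The variable $O_z^2$ is at most the sum of $j\sum_{g\in\gamma}(\nabla\psi_g)^2$ over all $j \geq 1$ and all self-avoiding paths $\gamma$ of $j$ such edges starting at $z$. A given edge lies on at most $2j\Delta^{j-1}$ oriented paths of $j$ edges. Thus, by Proposition~\ref{prop:taut},
\begin{equation}\label{eq:osc}
 \sum_z\E[O_z^2]\leq\frac{\cG(a)}{8\Delta}.
\end{equation}

Now fix $\rho$. Let $b_e(\phi)$ equal 1 if $s_e\leq\delta/2$ and 0 if $s_e\geq\delta$, with linear interpolation in between. For $t\geq0$, let $\mu_z(t)$ be the maximum of $\psi$ over the component of $z$ in the graph formed by the edges with $b_e>t$. Define
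\[
 Y_z(\phi):=\int_0^1\mu_z(t)\,\dd t.
\]
Then $|Y_z-\psi_z|\leq O_z$, and $\nabla Y_e=0$ whenever $s_e\leq\delta/2$.

Suppose that $b$ and $b'$ differ by at most $\varepsilon$ in every component. The corresponding functions satisfy $\mu'_z(t)\geq\mu_z(t+\varepsilon)$ and $\mu_z(t)\geq\mu'_z(t+\varepsilon)$. Hence the two values of $Y_z$ differ by at most $\varepsilon$ times the length of any interval containing the ranges of $\mu_z$ and $\mu'_z$. It follows that $Y_z$ is a Lipschitz function of $\phi$. Near a given $\phi$, the edges with $s_e>\delta$ keep $b_e=0$, so these ranges stay in $[\psi_z,\psi_z+O_z]$. Each $b_e$ is $(2\sqrt2/\delta)$-Lipschitz. Therefore, the gradient of $Y_z$ with respect to $\phi$ has norm at most $3O_z/\delta$ almost everywhere.

Let $\mathcal Y(\phi)\in\cX_p$ be the orthogonal projection of the vector that moves each particle $z$ by $Y_z(\phi)$ in the first coordinate. Let $D$ be the Jacobian matrix of $\mathcal Y$. It is bounded, and
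\[
 \tr(D^2)\leq\tr(DD^T)\leq\frac9{\delta^2}\sum_zO_z^2.
\]
For small $|t|$, the map $\Phi_t(\phi):=\phi+t\,\mathcal Y(\phi)$ is bi-Lipschitz. It sends $K_\rho$ into itself, because edges with slack at most $\delta/2$ are unchanged and the others change by $O(t)$. By the change of variables formula for Lipschitz maps \citep[Section 3.3]{EG1992},
\[
 1\geq\frac{\vol\Phi_t(K_\rho)}{\vol K_\rho}=1+t\,\E[\tr D\mid\rho]+\frac{t^2}2\,\E\big[(\tr D)^2-\tr(D^2)\mid\rho\big]+O(t^3).
\]
This holds for both signs of $t$. Hence $\E[\tr D\mid\rho]=0$ and $\E[(\tr D)^2\mid\rho]\leq\E[\tr(D^2)\mid\rho]$. Moreover, $K_\rho\setminus\Phi_t(K_\rho)$ has volume $O(t^2)$, so
\[
 \int_{K_\rho}X(\Phi_t(\phi))\det(I+tD)\,\dd\phi=\int_{K_\rho}X(\phi)\,\dd\phi+O(t^2).
\]
Comparing the terms of first order gives $\E[\sum_za_zY_z\mid\rho]=-\E[X\tr D\mid\rho]$. We average over $\rho$ and use the Cauchy--Schwarz inequality and \eqref{eq:osc} to obtain
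\begin{equation}\label{eq:CR}
 \Big(\E\sum_za_zY_z\Big)^2\leq\E[X^2]\,\frac{9\,\cG(a)}{8\Delta\delta^2}.
\end{equation}

Finally, $\sum_za_z^2=|\bL\psi|^2\leq2\Delta\,\cG(a)$, since $\lambda_n\leq2\Delta$. By \eqref{eq:osc},
\[
 \E\sum_za_zY_z\geq\sum_za_z\psi_z-\Big(\sum_za_z^2\Big)^{1/2}\Big(\sum_z\E[O_z^2]\Big)^{1/2}\geq\frac{\cG(a)}2.
\]
Inserting this in \eqref{eq:CR} gives $\E[X^2]\geq(2\Delta\delta^2/9)\,\cG(a)$, which completes the proof.
\end{proof}

\begin{Lemma}[Contraction of a few coordinates]\label{lem:scaling}
Let $K$ be a bounded symmetric convex subset of a Euclidean space, $\pi$ a linear map from that space to $\re^j$, and $B\subset\re^j$ a symmetric convex set containing $\pi(K)$. Then, for $0<t\leq1$,
\[
 \vol\{u\in K:\pi(u)\in tB\}\geq t^j\vol K.
\]
\end{Lemma}

\begin{proof}
Replacing $\re^j$ by the range of $\pi$ can only decrease $j$, so we may suppose that $\pi$ is onto. The image under $\pi$ of the Lebesgue measure on $K$ has a density $\varphi$ proportional to the volume of the fibres. This density is even, and it is log-concave by Pr\'ekopa's theorem. Hence $\varphi(tw)\geq\varphi(w)$ for all $w$, and
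\[
 \int_{tB}\varphi(w)\,\dd w=t^j\int_B\varphi(tw)\,\dd w\geq t^j\int_B\varphi(w)\,\dd w=t^j\vol K.\qedhere
\]
\end{proof}

\end{document}
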